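\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Smooth Local Solutions of Mixed Type Equations]{Smooth Local Solutions of Mixed Type Equations and Isometric Embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth surface has a $C^\infty$ local isometric embedding in $\R^3$ if its Gaussian curvature $K$ is nonnegative between two Lipschitz graphs, is nonpositive outside them, and has a negative part which oscillates a bounded number of times. This weakens the hypothesis and strengthens the conclusion of a theorem of Khuri, and it covers every smooth metric with $K\geq0$. We also determine which second order Taylor polynomials of $K$ guarantee a smooth local embedding. The existence results hold for the prescribed Gaussian curvature equation as well.
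\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

The local isometric embedding problem asks whether a given point of a 2-dimensional Riemannian manifold has a neighborhood isometric to a surface in $\R^3$. If $g$ is the metric and $K$ its Gaussian curvature, this amounts to finding a function $z$ with $|\nabla_gz|<1$ for which $g-dz^2$ is flat, that is, a local solution of the Darboux equation
\begin{equation}\label{darboux}
\det\nabla_{ij}z=K(\det g)(1-|\nabla_g z|^2).
\end{equation}
A companion problem is to find a graph $z=z(x,y)$ whose Gaussian curvature is a given function $K$. It leads to
\begin{equation}\label{prescribed}
\det\partial_{ij}z=K(1+|\nabla z|^2)^2 .
\end{equation}
Both equations are elliptic where $K>0$ and hyperbolic where $K<0$, and near such points smooth solutions exist by classical theory \cite{HanHong}.

Near a zero of $K$, many of the known results give only \textit{sufficiently smooth} solutions, meaning $C^m$ solutions on neighborhoods which may shrink to a point as $m\to\infty$. Lin found such solutions when $K\geq0$ \cite{Lin1} and when $\nabla K\neq0$ \cite{Lin2}. Smooth solutions were obtained by Nakamura and Maeda \cite{NM} when $\nabla K\ne0$. Under additional hypotheses such as finite order vanishing, they were also obtained by Hong and Zuily \cite{HZ} for $K\geq0$ and by Han, Hong, and Lin \cite{HHL} for $K\leq0$. Curvatures vanishing to finite order on one curve, on two transverse curves, and on two tangent curves are treated in \cite{Han,Khuri1}, \cite{HK1,HK2}, and \cite{TYLin}, respectively. Khuri \cite{Khuri2} allowed sign changes of infinite order, and produced sufficiently smooth solutions whenever
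\begin{equation}\label{khuri}
\nabla_VK\geq\eps_0(|\nabla K|+|K|)
\end{equation}
near the point, for a smooth vector field $V$ and a constant $\eps_0>0$. Some hypothesis is needed: a recent preprint of OpenAI \cite{OpenAI} constructs a smooth metric with no smooth local isometric immersion in $\R^3$. Its curvature takes both signs and vanishes to infinite order, and the cases $K\geq0$ and $K\leq0$ are left unsettled there.

We say that a function on an interval has \textit{at most $N$ monotone pieces} if the interval is a union of $N$ subintervals on each of which the function is weakly monotone. All data in this paper are $C^\infty$. The main theorem is the following.

\begin{theorem}\label{main}
Suppose that, in some coordinates centered at a point, $K$ has the following two properties.
\begin{itemize}
\item[(S)] There are Lipschitz functions $\gamma_-\leq\gamma_+$ on $\R$ such that, near the origin, $K\geq0$ where $\gamma_-(x)<y<\gamma_+(x)$, and $K\leq0$ where $y<\gamma_-(x)$ or $y>\gamma_+(x)$.
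\item[(O)] There is an integer $N\geq1$ such that, for all small $\lambda>0$ and all smooth $\sigma:[-1,1]\to[-1,1]$ with $\|\sigma'\|_{C^N}\leq1/N$, the function $t\mapsto\min\{K(\lambda\sigma(t),\lambda t),0\}$ has at most $N$ monotone pieces.
\end{itemize}
Then \eqref{darboux} and \eqref{prescribed} have $C^\infty$ solutions near the point. In the case of \eqref{darboux}, $g$ has a $C^\infty$ local isometric embedding in $\R^3$.
\end{theorem}

The two graphs may touch or coincide, and they need not pass through the origin. Condition (S) prevents $K$ from taking the signs $+,-,+$ in succession along a nearly vertical curve. Condition (O) concerns only the negative part of $K$. It rules out the infinite oscillation which can make weakly hyperbolic Cauchy problems ill posed \cite{CS}.

\begin{corollary}\label{cor}
The conclusion of Theorem \ref{main} holds in each of the following cases.
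\begin{itemize}
\item[(a)] $K\geq0$ near the point.
\item[(b)] For some smooth vector field $V$ and some $\eps_0>0$, we have $|\nabla_VK|\geq\eps_0(|\nabla K|+|K|)$ at all nearby points where $K<0$.
\item[(c)] $K$ satisfies \textup{(S)} and vanishes to finite order at the point.
\end{itemize}
\end{corollary}

Part (b) improves the theorem of \cite{Khuri2} in three ways. The solution is $C^\infty$, nothing is assumed where $K\geq0$, and $\nabla_VK$ may take both signs. Part (a) is the $C^\infty$ form of Lin's theorem \cite{Lin1}, which to our knowledge was open. Part (c) includes the finite order curvatures whose zero set is one $C^1$ curve or two transverse ones, and the elliptic cusps of \cite{TYLin}, though not the hyperbolic cusps treated there.

Our second result shows that (S) cannot be omitted from Theorem \ref{main} or from part (c). It also identifies the 2-jets of $K$ which force embeddability.

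\begin{theorem}\label{jets}
\textup{(i)} If the second order Taylor polynomial of $K$ at a point is not the square of a real linear form, then the conclusion of Theorem \ref{main} holds.

\textup{(ii)} For every real linear form $\ell$ there is a smooth metric whose curvature agrees with $\ell^2$ to infinite order at the origin, and for which no neighborhood of the origin has a smooth isometric immersion in $\R^3$.
\end{theorem}

For $\ell=0$, part (ii) is the theorem of \cite{OpenAI}. For $\ell\ne0$ we deduce it from the main proposition of that preprint, on which none of our existence results depend. We do not decide whether (O) can be omitted. That question contains the general case $K\leq0$. A counterexample for $K\leq 0$ was announced in \cite{NY}; see \cite{OpenAI} for a discussion of its status.

The proofs rest on the linear equation
\begin{equation}\label{linear}
Lu=u_{yy}+(ku_x)_x+Aku_x+Du=f\quad\text{in}\quad\Omega=\R\times(-1,1).
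\end{equation}
To obtain smooth solutions we need estimates of every order $m$, under a smallness assumption independent of $m$. Let $|u|_j$ be the largest of the sup norms of the derivatives of $u$ of order at most $j$, and for $\theta\geq1$ put $|u|_{m,\theta}=\max_{j\leq m}\theta^{-j}|u|_j$. Given $\kappa$, $m$, and $\theta$, call $e\in C^\infty(\R^2)$ \textit{admissible} if it is supported in $[-3,3]^2$ and
\[
|e|_4\leq\kappa,\qquad |e|_{4+j}\leq\theta^j\quad(1\leq j\leq m).
\]
We assume that $A$ and $D$ are admissible, and consider two types of $k$.

\textit{Type I.} Here $k=\rho k_0$ with $k_0$ and $\rho-1$ admissible. The function $k_0$ satisfies (S) on all of $\R^2$, with 1-Lipschitz functions $\gamma_-\leq\frac12$ and $\gamma_+\geq-\frac12$. For each $x$, $\min\{k_0(x,\cdot),0\}$ has at most $N$ monotone pieces on $[-1,1]$. Finally, for given $\eta,\tau>0$ and all $(x,y)\in\Omega$,
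\begin{equation}\label{good}
(|k_x|+|k_{xx}|)(x,y)>\eta\quad\Longrightarrow\quad\max_{|y'-y|\leq\eta}|k(x,y')|\geq\tau .
\end{equation}

\textit{Type II.} Here $k=\mu(p-y^2)$, where $p$ is admissible and $\mu\in(0,\kappa]$ is a constant.

\begin{theorem}\label{lin}
There are an absolute constant $\kappa>0$, an integer $\nu=\nu(N)$, and numbers $\eta_m\in(0,1)$ with the following property. Let $m\geq\nu+2$ be even and $\theta\geq1$. Let $k$ be of type I with $\eta=\eta_m$, or of type II. Then for each smooth $f$ on $\overline\Omega$ supported in $|x|\leq3$, equation \eqref{linear} has a solution with
\[
|u|_{m-\nu,\theta}\leq C\theta^{\nu}|f|_{m,\theta},
\]
where $C$ depends only on $m$, $N$, and $\tau$.
\end{theorem}

Decreasing $\eta$ strengthens \eqref{good}, so we take $\eta_m$ nonincreasing in $m$. Condition \eqref{good} yields a compactness estimate in the spirit of Kohn and Nirenberg \cite{KN}. It can fail if $K$ vanishes along an asymptotic arc of the surface being constructed. We remove such arcs by a small bending, which turns the null direction of the Hessian at every zero of $K$.

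Several tools are borrowed. The normal form \eqref{linear} is taken from \cite{HK1}. The use of multipliers together with negative norms goes back to Friedrichs, Morawetz, Berezanskii, and Didenko; see \cite{Khuri2,LMP}. The regularized energy in Section \ref{sec2} is modeled on \cite{CJS}, and the iteration is that of Moser \cite{Moser}.

Section \ref{sec2} reduces Theorem \ref{lin} to an inequality for the adjoint and solves the Cauchy problem in the hyperbolic regions. Theorem \ref{lin} is proved in Section \ref{sec3}, Theorem \ref{main} in Section \ref{sec4}, and the remaining results in Section \ref{sec5}. Two real variable lemmas are proved in the appendix, Section \ref{sec6}.

\section{Negative Norms and the Hyperbolic Regions}\label{sec2}

In proving Theorem \ref{lin} we may assume that $h=1/\theta$ is small in terms of $m$, $N$, and $\tau$, since multiplying $\theta$ by a constant only changes $C$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the inner product and norm of $L^2(\Omega)$. For $j\in\mathbb Z$ set
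\[
\|u\|_j=\|(1-h^2\partial_x^2)^{j/2}u\| .
\]
The formal adjoint of $L$ is
\[
L^*=L_0-Ak\partial_x+D-(Ak)_x,\qquad L_0=\partial_y^2+\partial_xk\partial_x .
\]

\begin{lemma}\label{duality}
The conclusion of Theorem \ref{lin} holds with $\nu=\nu_0+2$ provided that
\begin{equation}\label{dual}
\|v\|_{-m}\leq C\theta^{\nu_0}\|L^*v\|_{\nu_0-m}\quad\text{for all }v\in C_c^\infty(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
The Hahn-Banach theorem, applied to $L^*v\mapsto(f,v)$, gives a distribution solution which satisfies the case $i=0$ of
\[
\|(h\partial_y)^iu\|_{m-\nu_0-i}\leq C\theta^{\nu_0}|f|_{m,\theta},\qquad 0\leq i\leq m-\nu_0 .
\]
The case $i=2$ follows by solving \eqref{linear} for $u_{yy}$. The case $i=1$ follows by interpolation in $y$, after a Fourier transform in $x$. The other cases follow inductively by differentiating the equation, as the coefficients are bounded in $|\cdot|_{m,\theta}$. Finally, the Sobolev inequality at scale $h$ costs two derivatives and a factor $\theta$.
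\end{proof}

For the rest of this section $k$ is of type I. Let
\[
\cH_+=\{y>\gamma_+\},\quad\cH_-=\{y<\gamma_-\},\quad\cH=\cH_+\cup\cH_-,\quad d=(y-\gamma_+)_++(\gamma_--y)_+ .
\]
Note that $d\leq2$ in $\Omega$. For $0<\delta\leq\kappa$ put $G=(\delta+\max\{-k_0,0\})^{1/2}$. We take $\kappa$ so small that $G\leq\frac14$. The next lemma is proved in the appendix.

\begin{lemma}\label{osc}
In $\Omega\cap\cH_+$ we have $|G_x|\leq Cd^{-1/2}$. Moreover there is an integer $N_1=N_1(N)$ such that
\[
\int\frac{|G_y|}{G}\,dy\leq N_1\log\frac1\delta
\]
along every compact Lipschitz arc $x=\sigma(y)$ in $\overline\Omega\cap\cH_+$ with $|\sigma'|\leq2G$.
\end{lemma}

\begin{lemma}\label{cauchy}
Let $n=N_1+1$ and $m>2n$. For each $f\in C_c^\infty(\Omega\cap\cH)$ there is a solution of $Lu=f$ in $\Omega$ with
\[
\|u\|_{m-1-2n}\leq C\theta^{2n}\|f\|_{m-1},\qquad C=C(m,N).
\]
\end{lemma}

\begin{proof}
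By linearity and reflection in $y$ we may assume that $f$ is supported in $\cH_+$. Let $\Sigma\subset\overline\Omega$ be the union of the cones $|x-x'|\leq\frac12(y-y')$ with $(x',y')\in\operatorname{supp}f$. This is a compact subset of $\cH_+$.

In $\cH_+$ the operator $L_\delta=L-\delta\partial_x\rho\partial_x$ has principal part $\partial_y^2-\rho G^2\partial_x^2$. It is strictly hyperbolic there, with speeds at most $2G\leq\frac12$. Modify it away from $\Sigma$ so that it is strictly hyperbolic everywhere, with speeds at most $\frac12$, and solve the Cauchy problem with zero data on $y=-1$. By finite propagation speed we obtain a smooth solution of $L_\delta u_\delta=f$ in $\Omega$ which is supported in $\Sigma$. It depends smoothly on $\delta$.

We next construct a weight. Take $\zeta\in C_c^\infty(\cH_+)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $\Sigma$, and set
\[
W(x,y)=\sup\int_{-1}^y\frac{2\zeta|G_y|}{G}(\sigma(t),t)\,dt .
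\]
Here $\sigma'=2\alpha(t)G(\sigma,t)$ and $\sigma(y)=x$, and the supremum is over measurable $\alpha$ with $|\alpha|\leq1$. By Gronwall's inequality $W$ is Lipschitz. A curve of this kind cannot leave $\cH_+$ once it has entered, so $0\leq W\leq2N_1\log(1/\delta)$ by Lemma \ref{osc}. Prolonging curves with $\alpha=\pm1$ shows that
\begin{equation}\label{HJ}
W_y-2G|W_x|\geq2|G_y|/G\quad\text{a.e. in }\Sigma .
\end{equation}

Let $u$ be smooth and supported in $\Sigma$, and let $j<m$. Put $u_i=(h\partial_x)^iu$ and
\[
e=\sum_{i\leq j}\big(u_{i,y}^2+\rho G^2u_{i,x}^2+u_i^2\big),\qquad e'=2\rho G^2\sum_{i\leq j}u_{i,x}u_{i,y},
\]
so that $|e'|\leq2Ge$. By admissibility,
\[
u_{i,yy}-(\rho G^2u_{i,x})_x=(h\partial_x)^iL_\delta u+\big(i(\rho G^2)_x-Ak\big)u_{i,x}+\sum_{l\leq i}O(1)u_l .
\]
The coefficient of $u_{i,x}$ is $O(Gd^{-1/2})$ by Lemma \ref{osc}. Hence
\[
\partial_ye-\partial_xe'\leq\Big(\frac{2|G_y|}G+Cd^{-1/2}\Big)e+\sum_{i\leq j}|(h\partial_x)^iL_\delta u|^2 .
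\]
Multiply by $\omega=\exp(-W-\lambda\sqrt d)$ and integrate over $\Omega$. The boundary term on $y=1$ has a favorable sign, and $(\sqrt d)_y-2G|(\sqrt d)_x|\geq\frac14d^{-1/2}$. For $\lambda=\lambda(m)$ large, \eqref{HJ} therefore gives
\[
[u]_j\leq[L_\delta u]_j,\qquad\text{where}\quad[u]_j^2=\sum_{i\leq j}\int_\Omega\omega u_i^2 .
\]

We apply this repeatedly, with the same weight, to the equations
\[
L_\delta\partial_\delta^iu_\delta=i\,\partial_x\rho\partial_x\partial_\delta^{i-1}u_\delta .
\]
This gives $[\partial_\delta^iu_\delta]_j\leq C\theta^{2i}[f]_{j+2i}$ for $j+2i<m$. Since $C^{-1}\delta^{2N_1}\leq\omega\leq1$, we find
\[
\|\partial_\delta^iu_\delta\|_{m-1-2n}\leq C\delta^{-N_1}\theta^{2n}\|f\|_{m-1},\qquad0\leq i\leq n .
\]
The power of $\delta$ here does not depend on $i$. Expand $u_\delta$ by Taylor's formula about $\delta=\kappa$. The remainder is
\[
\frac1{(n-1)!}\int_\kappa^\delta(\delta-t)^{n-1}\partial_t^nu_t\,dt,
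\]
and $|\delta-t|^{n-1}\leq t^{N_1}$ in this integral. Thus $u_\delta$ satisfies the asserted estimate uniformly in $\delta$, and a weak limit as $\delta\to0$ solves $Lu=f$.
\end{proof}

\section{Proof of Theorem \ref{lin}}\label{sec3}

We prove \eqref{dual} with $\nu_0=2n+1$. Consider the Fourier multipliers
\[
R=(1+h\partial_x)^{-1},\qquad T=h\partial_xR=1-R,\qquad P=(1-h^2\partial_x^2)^s,
\]
where $s\leq m/2$ is an integer. The operators $R$ and $T$ have norm at most one. The adjoint $T^*$ is obtained by replacing $h$ with $-h$, and $\|T^*\phi\|=\|T\phi\|$. For a Lipschitz function $e$,
\begin{equation}\label{comm}
T+T^*=2T^*T,\qquad[T,e]=hRe_xR,\qquad[T,e]\partial_x=Re_xT .
\end{equation}
Below, $\phi$ and $\psi$ are smooth, rapidly decreasing in $x$, and vanish near $y=\pm1$. In particular $\|\phi\|\leq2\|\phi_y\|$.

Write $P=\pi(\partial_x)$ with $\pi$ a polynomial. The Leibniz formula gives
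\begin{equation}\label{leibniz}
P^{-1}(eP\phi)=\sum_{j=0}^{2s}Q_j\big((\partial_x^je)\phi\big),\qquad Q_j=\frac{(-1)^j}{j!}\frac{\pi^{(j)}}{\pi}(\partial_x).
\end{equation}
The symbol of $Q_j$ is $O(h^j(1+h|\xi|)^{-j})$, and $\partial_xQ_1=-2sT^*T$. We claim that
\begin{equation}\label{conj}
P^{-1}L^*P\phi=L^*\phi-2sT^*T(k_x\phi_x)+O(\cN+h\|\phi\|),
\end{equation}
where
\[
\cN=\|(|k|+|k_x|+|k_{xx}|)T\phi\| .
\]
The error is measured in $L^2$, with a constant depending only on $m$. To see this, apply \eqref{leibniz} to each coefficient, and write $e\phi_x=(e\phi)_x-e_x\phi$ in the terms not displayed in \eqref{conj}. The two terms $\partial_x^2Q_2(k_{xx}\phi)$ and $\partial_xQ_1((Ak)_x\phi)$ are bounded by multiples of $\|T(k_{xx}\phi)\|$ and $\|T((Ak)_x\phi)\|$. By \eqref{comm} they are $O(\cN+h\|\phi\|)$. Every other term is $O(h\|\phi\|)$ by admissibility.

We also record the multiplier identity. If $a=a(x)$ and $c$ are smooth and $b$ is Lipschitz, then
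\begin{align}\label{abc}
\begin{split}
(L_0\phi,b\phi_y-a\phi_x-c\phi)
={}&\int_\Omega\big(c-\tfrac12b_y-\tfrac12a'\big)\phi_y^2-b_xk\phi_x\phi_y-\tfrac12(L_0c)\phi^2\\
&+\int_\Omega\big(ck+\tfrac12(bk)_y+\tfrac12a'k-\tfrac12ak_x\big)\phi_x^2 .
\end{split}
\end{align}

\subsection*{Type I}
We need the following fact, which is proved in the appendix.

\begin{lemma}\label{exp}
Let $I\neq\R$ be an open interval and $\varrho=\operatorname{dist}(\cdot,\partial I)$. If $\varphi\in L^2(I)$ and $P\varphi=0$ in $I$, then $\|\varrho\varphi'\|_{L^2(I)}\leq C_s\|\varphi\|_{L^2(I\cap\{\varrho\leq h\})}$.
\end{lemma}

Let $v\in C_c^\infty(\Omega)$, $2s=m$, $\phi=P^{-1}v$, and $E=\int_\Omega\phi_y^2+|k|\phi_x^2$. In \eqref{abc} choose
\[
a=0,\qquad b=(\gamma_--y)_+-(y-\gamma_+)_+,\qquad c=\tfrac14 .
\]
Then $|b|=d$ and $|b_x|\leq1$, while $b_y=-1$ in $\cH$ and $b=0$ elsewhere. The coefficient of $\phi_y^2$ is at least $\frac14$, and by (S) that of $\phi_x^2$ is $\frac14|k|+\frac12bk_y$ almost everywhere. In $\cH_\pm$ we have $k(x,y\pm4d)\leq0$, so Taylor's formula gives $bk_y\geq-\frac14|k|-C\kappa d^2$. The mixed term and the lower order terms of $L^*$ contribute at most $C\sqrt\kappa E$. These constants are absolute, so for a small absolute $\kappa$,
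\begin{equation}\label{morawetz}
(L^*\phi,b\phi_y-\tfrac14\phi)\geq\tfrac1{10}E-\|d\phi_x\|^2 .
\end{equation}

Consider now the second term in \eqref{conj}. By \eqref{comm},
\[
\|bT^*T(k_x\phi_x)\|\leq\|bk_x\phi_x\|+\|hR(k_x\phi_x)\|\leq\|d\phi_x\|+\cN+Ch\|\phi\| .
\]
With $\varphi=(1-h^2\partial_x^2)^{-1}\phi$ we have
\[
\phi_x\,T^*T\phi=\tfrac12\partial_x\big(h^4\varphi_{xx}^2-h^2\varphi_x^2\big)=\tfrac12\partial_x(T\phi\cdot T^*\phi),
\]
and therefore $|(T^*T(k_x\phi_x),\phi)|\leq\cN\|\phi\|$. Pairing \eqref{conj} with $b\phi_y-\frac14\phi$ and using \eqref{morawetz}, we obtain
\begin{equation}\label{basic}
E^{1/2}\leq C_m\big(\|L^*v\|_{-m}+\cN+\|d\phi_x\|+h\|\phi\|\big).
\end{equation}

To estimate $\cN$, let $\psi=T\phi$, extended by zero outside $\Omega$, and assume without loss of generality that $\tau\leq\eta$. Suppose that $|k_x|+|k_{xx}|>\eta$ at $(x,y)$. By \eqref{good} and $|k_y|\leq1$, we have $|k(x,\cdot)|\geq\tau/2$ on an interval of length $\tau$ within distance $2\eta$ of $y$. Comparing $\psi(x,y)$ with its values on that interval gives
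\[
\psi(x,y)^2\leq\int_{y-2\eta}^{y+2\eta}\big(8\tau^{-3}k^2\psi^2+4\eta\psi_y^2\big)(x,t)\,dt .
\]
Integrate this over all such points. At the other points use $|k_x|+|k_{xx}|\leq\eta$. The result is $\cN\leq C\eta\|\psi_y\|+C_\tau\|k\psi\|$, with $C$ absolute. Now $\|\psi_y\|\leq E^{1/2}$ and $\|k\psi\|\leq h\|(k\phi)_x\|+h\|\phi\|$, so
\begin{equation}\label{compact}
\cN\leq(C\eta+C_\tau h)E^{1/2}.
\end{equation}

It remains to estimate $\|d\phi_x\|$. For $f$ and $u$ as in Lemma \ref{cauchy},
\[
|(v,f)|=|(L^*v,u)|\leq C\theta^{2n}\|L^*v\|_{\nu_0-m}\|f\|_{m-1}.
\]
By the Hahn-Banach theorem, $v$ agrees in $\Omega\cap\cH$ with some $v_1$ satisfying $\|v_1\|_{1-m}\leq C\theta^{2n}\|L^*v\|_{\nu_0-m}$. Write $\phi=\phi_1+\phi_2$ with $\phi_1=P^{-1}v_1$. Then
\[
\|\phi_1\|+\|\partial_x\phi_1\|\leq C\theta^{\nu_0}\|L^*v\|_{\nu_0-m},\qquad P\phi_2=0\ \text{ in }\Omega\cap\cH .
\]
For almost every $y$, apply Lemma \ref{exp} to $\phi_2(\cdot,y)$ on each component of $\{x:d(x,y)>0\}$. There $d\leq\varrho$, and if the component is $\R$ then $\phi_2(\cdot,y)=0$. Hence
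\[
\|d\,\partial_x\phi_2\|\leq C\|\phi_2\|_{L^2(\{0<d\leq h\})}.
\]
The set $\{0<d\leq h\}$ meets each vertical line in measure at most $2h$, so the $L^2$ norm of $\phi$ over it is at most $2h^{1/2}\|\phi_y\|$. Therefore
\begin{equation}\label{outer}
\|d\phi_x\|\leq C\theta^{\nu_0}\|L^*v\|_{\nu_0-m}+Ch^{1/2}E^{1/2}.
\end{equation}
Insert \eqref{compact} and \eqref{outer} in \eqref{basic}. Choose $\eta=\eta_m$ small, and then $h$ small. Since $\|v\|_{-m}=\|\phi\|\leq2E^{1/2}$, this proves \eqref{dual}.

\subsection*{Type II}
This case is needed only for Theorem \ref{jets}. Write $k=\mu\hat k$, and now set
\[
E(\psi)=\int_\Omega\psi_y^2+\mu(\hat k^2+\hat k_x^2)\psi_x^2,\qquad
\mathcal L_M\psi=L_0\psi-Ak\psi_x-M(k_x\psi_x).
\]

\begin{lemma}\label{typeII}
If $M=2$, then $E(\psi)\leq C\|\mathcal L_M\psi\|^2$ with $C$ absolute. If $M=1+T+2sT^*T$, then $E(\psi)\leq C_s(\|\mathcal L_M\psi\|^2+\|\psi\|^2)$.
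\end{lemma}

\begin{proof}
The zero set of $\hat k_y$ is a graph $y=\gamma(x)$. Let $t=y-\gamma(x)$ and $a_0(x)=\hat k_x(x,\gamma(x))$. Then
\[
|\gamma|_3+|a_0|_3\leq C\kappa,\qquad\hat k_y=-(2+O(\kappa))t,\qquad|\hat k_x-a_0|\leq\kappa|t| .
\]
Put $\Lambda=(1+\|M\|)^{-2}$ and $\omega=\cosh\lambda t$, and choose
\[
a=\Lambda a_0,\qquad b=-\lambda^{-1}\sinh\lambda t,\qquad c=\omega(\tfrac12+\tfrac18\hat k)-\tfrac12a',
\]
with $b=-t$ if $\lambda=0$. Let
\[
I=\int_\Omega\omega\psi_y^2+\mu\big(\omega\hat k^2+|bt|+\Lambda a_0^2\big)\psi_x^2 .
\]
Since $t^2\leq|bt|$, we have $E(\psi)\leq C\Lambda^{-1}I$.

In \eqref{abc} the coefficient of $\psi_y^2$ is at least $\frac34\omega$. That of $\psi_x^2$ is at least $\mu(\frac18\omega\hat k^2+\frac34|bt|)-\frac12ak_x$. In both cases $(M\varphi,\varphi)\geq\|\varphi\|^2$, and so
\[
(M(k_x\psi_x),a\psi_x)-\tfrac12(k_x\psi_x,a\psi_x)\geq\tfrac14\mu\Lambda\|a_0\psi_x\|^2-\kappa^2\mu\|t\psi_x\|^2 .
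\]
Since $|b_x|\leq C\kappa\omega$ and $|b|\leq2\omega$, the mixed term and $(Ak\psi_x,b\psi_y-a\psi_x)$ are $O(\kappa I)$. Hence
\begin{align}\label{II}
\begin{split}
\tfrac1{10}I\leq{}&(\mathcal L_M\psi,b\psi_y-a\psi_x-c\psi)+(M(k_x\psi_x),b\psi_y)\\
&-(Ak\psi_x+M(k_x\psi_x),c\psi)+\tfrac12((L_0c)\psi,\psi).
\end{split}
\end{align}

If $M=2$, take $\lambda=0$. Then $L_0c=-\frac14+O(\kappa)\leq0$, and the two middle terms are $O(\sqrt\kappa I)$. This gives the first estimate.

In the second case, the last two terms are at most $C_{s,\lambda}(I^{1/2}+\|\psi\|)\|\psi\|$. Put $\beta=b\omega^{-1/2}$. By \eqref{comm},
\[
|(M(k_x\psi_x),b\psi_y)|\leq I^{1/2}\|\beta M(k_x\psi_x)\|\leq I^{1/2}\big(C_s\|\beta k_x\psi_x\|+C_{s,\lambda}\|\psi\|\big).
\]
For any $B>0$, the quantity $\beta^2\leq|b|/\lambda$ is at most $|bt|/B$ where $\lambda|t|\geq B$, and at most $e^B\lambda^{-2}$ elsewhere. Thus
\[
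\|\beta k_x\psi_x\|^2\leq C_s(B^{-1}+e^B\lambda^{-2})I .
\]
Choosing $B$ and then $\lambda$ large, depending only on $s$, we obtain the second estimate from \eqref{II}.
\end{proof}

Now let $2s=m-2$ and $P_0=(1+\partial_x)^2$. Formula \eqref{leibniz}, applied to $P_0$, gives
\[
P_0^{-1}L^*P_0=\mathcal L_2+Z .
\]
Here $Z$ is a finite sum of operators, each of which is multiplication by a derivative of order at most three of $k$, $Ak$, or $D$, followed by a fixed bounded Fourier multiplier in $x$. Hence $\|Z\|\leq C\kappa$ with $C$ absolute, while $P^{-1}ZP-Z$ and $[T,Z]$ are $O(h)$.

Put $\phi=P^{-1}P_0^{-1}v$, $\psi=T\phi$, and $F=P^{-1}P_0^{-1}L^*v$. The computation which gave \eqref{conj} now gives
\[
F=\mathcal L_2\phi+Z\phi-2sT^*T(k_x\phi_x)+O(\mu\|\psi\|+h\|\phi\|).
\]
By \eqref{comm}, $T(e\phi_x)=e\psi_x+R(e_x\psi)$. In particular $TL_0\phi=L_0\psi+R(k_x\psi)_x$. Applying $T$ to the last display, we find
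\[
TF=\mathcal L_M\psi+O(\|\psi\|+h\|\phi\|),\qquad M=1+T+2sT^*T .
\]
The second estimate of Lemma \ref{typeII} yields
\[
\|T(k_x\phi_x)\|\leq\|k_x\psi_x\|+\mu\|\psi\|\leq C_m\sqrt\mu\,(\|F\|+\|\psi\|+h\|\phi\|).
\]
Apply the first estimate to $\phi$. Since $\kappa$ is small the term $Z\phi$ is absorbed, and
\[
E(\phi)^{1/2}\leq C_m\big(\|F\|+\sqrt\mu\|\psi\|+h\|\phi\|\big).
\]
As $\hat k_{yy}\leq-1$, the set $\{|\hat k|\leq\eta^2\}$ meets each vertical line in measure $O(\eta)$, for every $\eta>0$. Therefore
\[
\sqrt\mu\|\psi\|\leq C\eta^{1/2}\|\psi_y\|+\eta^{-2}\sqrt\mu\|\hat k\psi\|\leq C(\eta^{1/2}+\eta^{-2}h)E(\phi)^{1/2}.
\]
Taking $\eta$ and then $h$ small, we conclude that $\|\phi\|\leq C_m\|F\|$. The modulus of the symbol of $P_0P$ lies between $(1+h^2\xi^2)^{m/2}$ and $\theta^2(1+h^2\xi^2)^{m/2}$, so \eqref{dual} follows. By Lemma \ref{duality}, Theorem \ref{lin} is proved.

\section{Proof of Theorem \ref{main}}\label{sec4}

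\subsection*{Reduction to the linear equation}
If the origin lies in neither the band nor the two graphs of (S), then $K\leq0$ near it and we may take $\gamma_\pm=0$. Thus we may assume $\gamma_-(0)\leq0\leq\gamma_+(0)$. After replacing $x$ by a large multiple of $x$, the Lipschitz constants of $\gamma_\pm$ are at most $\frac1{20}$, and (O) holds for curves $\sigma$ with values in $[-5,5]$.

In these coordinates, after multiplying $K$ by a positive constant, both equations have the form
\begin{equation}\label{general}
\det\nabla_{ij}z=KF(x,y,\partial z),\qquad F(0)=1 .
\end{equation}
Here $\nabla$ is the connection of a metric $g$ whose curvature is a constant multiple of $K$. For \eqref{prescribed}, $g$ is the Euclidean metric. For small $\eps>0$ set
\begin{gather*}
z(\eps^2x,\eps^2y)=\eps^3\zeta(x,y),\qquad\zeta=\tfrac12x^2+w,\\
g_\eps=g(\eps^2\,\cdot),\qquad K_\eps=\eps^2K(\eps^2\,\cdot),\qquad F_\eps=F(\eps^2\,\cdot,\eps\partial\zeta).
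\end{gather*}
Let $H_{ij}$ be the Hessian of $\zeta$ with respect to $g_\eps$. Then \eqref{general} becomes
\[
\Phi(w):=\det H-K_\eps F_\eps=0 .
\]
By a \textit{solution} we mean a solution of this equation on $Q=[-1,1]^2$.

Functions on $Q$ are extended to $Q'=[-5,5]^2$ by a fixed linear operator which is bounded in every $C^j$ norm. After a rank one modification, we may assume that it extends the polynomial $xy$ to itself. We also use smoothing operators $S_\theta$ on $Q$ with
\[
|S_\theta u|_j\leq C\theta^{j-i}|u|_i,\qquad|u-S_\theta u|_i\leq C\theta^{i-j}|u|_j\qquad(i\leq j),
\]
together with the usual interpolation, product, and composition inequalities in $C^j$ norms \cite{Hormander}. Let
\[
r=N+9,\qquad\cU=\{w\in C^r(Q):|w|_r<\delta_0\},
\]
where $\delta_0$ is small.

For $w\in\cU$ put $q_w=H_{12}/H_{11}$ and $Y=Y_w=\partial_y-q_w\partial_x$ on $Q'$. The cofactor matrix of $H$ is
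\[
C^{ij}=H_{11}Y^iY^j+H_{11}^{-1}(\det H)\delta_1^i\delta_1^j .
\]
By the Ricci identity, the divergence of the tensor $C^{ij}/\det g_\eps$ equals $-\nabla\zeta$ times the curvature of $g_\eps$. With $\omega=(\det g_\eps)^{-1/2}$ it follows that
\begin{equation}\label{split}
\Phi'(w)u=L_wu+\omega^{-1}\big(\omega H_{11}^{-1}\Phi(w)u_x\big)_x,
\end{equation}
where
\[
L_wu=\omega^{-1}\partial_i\big(\omega H_{11}Y^i\,Yu\big)+\omega^{-1}\big(\omega H_{11}^{-1}F_\eps K_\eps u_x\big)_x+K_\eps\mathcal Du .
\]
Here $\mathcal D$ is a vector field depending on $\partial\zeta$, with coefficients $O(\eps)$.

Define $\Psi=\Psi_w=(X(x,y),y)$ on $[-4,4]^2$ by $X_y=-q_w(X,y)$ and $X(x,0)=x$. This map is close to the identity, it carries $\partial_y$ to $Y$, and the image of $[-2,2]\times[-1,1]$ contains $Q$. The pullback of $H_{11}^{-1}L_w$ has the form \eqref{linear} with an extra term $Bu_y$, and with
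\[
k=\rho\,K_\eps\circ\Psi,\qquad\rho=X_x^{-2}\,(F_\eps H_{11}^{-2})\circ\Psi .
\]
Conjugation by $\exp(-\frac12\int_0^yB)$ removes the extra term and changes only $A$ and $D$.

The functions $K_\eps\circ\Psi$, $\rho-1$, $A$, and $D$ involve at most five derivatives of $w$, and they vanish when $\eps=0$ and $w=0$. Differentiating the equation for $X$ and using the inequalities just cited, we see that each of them satisfies
\begin{equation}\label{tame}
|\cdot|_4\leq C(\eps+|w|_r),\qquad|\cdot|_{4+j}\leq C_j(1+|w|_{r+j}).
\end{equation}
The second bound also holds for $\Psi$, $\Psi^{-1}$, and the conjugating factor.

Fix a smooth $\chi:\R\to[0,1]$ which equals one on $[-2,2]$, is positive on $(-3,3)$, and vanishes elsewhere. Multiply the four functions above by $\chi(x)\chi(y)$. The first product is $k_0$, and we denote the resulting coefficient $\rho k_0$ by $k_w$.

For small $\delta_0$ and $\eps$, the curves $\sigma=X(x,\cdot)$ with $w$ smooth are among those allowed in (O). Hence $k_0$ has the monotonicity property of type I. It also has the sign property. Indeed, a graph in (S) which misses the origin lies outside $Q'$ after rescaling, and may be replaced by $y=\pm5$. A graph through the origin lies in $|y|\leq\frac14$. Its preimage under $\Psi$ is a 1-Lipschitz graph, which we continue horizontally for $|x|\geq3$.

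Let $\cG_{\eta,\tau}$ be the set of $w\in\cU$ for which $k_w$ satisfies \eqref{good}. By \eqref{tame} we may apply Theorem \ref{lin}, with a constant multiple of $\theta$, and obtain the following.

\begin{lemma}\label{inverse}
Let $m\geq\nu+2$ be even and $\theta\geq1$. Suppose that $w\in\cG_{\eta_m,\tau}$ is smooth and $|w|_{r+j}\leq M\theta^j$ for $1\leq j\leq m$. Then for each $f\in C^\infty(Q)$ there is $u$ with $L_wu=f$ on $Q$ and
\[
|u|_{m-\nu,\theta}\leq C\theta^\nu|f|_{m,\theta}.
\]
The constant $C=C(m,\tau,M)$ is independent of $\eps$.
\end{lemma}

\subsection*{The iteration}
Let $\alpha_*=4\nu+r+17$.

\begin{lemma}\label{NMlemma}
Let $\alpha_*\leq\alpha\leq\beta$ be integers and $\tau,M>0$. There are constants $\theta_*$ and $C$, independent of $\eps$, with the following property. Suppose that $\theta\geq\theta_*$, that $w_0$ is smooth, that the $C^r$ ball of radius $\theta^{-1/2}$ about $w_0$ lies in $\cG_{\eta_{2\beta},\tau}$, and that
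\[
|\Phi(w_0)|_0\leq\theta^{-\alpha},\qquad|w_0|_{r+j}\leq M\theta^j\quad(1\leq j\leq2\beta^2).
\]
Then there is a solution $w\in C^{\beta-\nu-2}(Q)$ with
\[
|w-w_0|_j\leq C\theta^{j+\nu+1-\alpha}\qquad(j\leq\alpha-\nu-2).
\]
\end{lemma}

\begin{proof}
Put $\theta_i=\theta^{(3/2)^i}$ and $\alpha_i=\min\{\alpha+i,\beta\}$. Define
\[
w_{i+1}=w_i+S_{\theta_{i+1}}u_i,\qquad L_{w_i}u_i=-\Phi(w_i),
\]
using Lemma \ref{inverse} with $m=2\beta$ and parameter $\theta_i$. We show by induction that $w_i$ lies in the given ball and satisfies the two bounds assumed for $w_0$, with $\theta_i,\alpha_i$ in place of $\theta,\alpha$.

Interpolation between $C^0$ and $C^{2\beta^2}$ gives $|\Phi(w_i)|_{2\beta,\theta_i}\leq C\theta_i^{1-\alpha_i}$. Hence
\begin{equation}\label{step}
|u_i|_j\leq C\theta_i^{j+\nu+1-\alpha_i},\qquad j\leq2\beta-\nu .
\end{equation}
In particular $|w_{i+1}-w_i|_{r+j}\leq C\theta_i^{-1}\theta_{i+1}^j$ for $0\leq j\leq2\beta^2$. For large $\theta$ this keeps $w_{i+1}$ in the ball and gives the required bounds for its derivatives. By \eqref{split} and Taylor's formula,
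\begin{align*}
|\Phi(w_{i+1})|_0&\leq C\big(|\Phi(w_i)|_1|u_i|_2+|u_i|_2^2+|u_i-S_{\theta_{i+1}}u_i|_2\big)\\
&\leq C\big(\theta_i^{2\nu+6-2\alpha_i}+\theta_i^{4+3\nu/2-\beta-\alpha_i}\big)\leq C\theta_i^{-1}\theta_{i+1}^{-\alpha_i-1}.
\end{align*}
This closes the induction. Since $\alpha_i=\beta$ for large $i$, summing \eqref{step} proves the lemma.
\end{proof}

\subsection*{Bending a solution}
For $0<\eta<1$, let $\cG_\eta$ be the set of $w\in\cU$ for which
\[
\max_{|y'-y|\leq\eta}|k_w(x,y')|+\big(\eta-|\partial_xk_w(x,y)|-|\partial_x^2k_w(x,y)|\big)_+>0\quad\text{on }\overline\Omega .
\]
These sets increase with $\eta$. The map $w\mapsto k_w$ is continuous from $C^r$ to $C^2$, and $k_w$ is supported in a fixed compact set. Hence $\cG_\eta$ is open, and each of its points has a neighborhood contained in some $\cG_{\eta,\tau}$.

\begin{lemma}\label{generic}
Suppose that $w_i\to w$ in $\cU$, and that for each $i$ we have $q_{w_i}\neq q_w$ at every point of $Q'$. Then for each $\eta$ we have $w_i\in\cG_\eta$ for all large $i$.
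\end{lemma}

\begin{proof}
Suppose not. Along a subsequence there are vertical segments $I_i$ of length $2\eta$, centered in $\overline\Omega$, such that $k_{w_i}=0$ on $I_i$ and $|\partial_xk_{w_i}|+|\partial_x^2k_{w_i}|\geq\eta$ at the center. We may assume that they converge to a segment $I$, which has the same properties for $k_w$. Since $k_w$ vanishes to infinite order for $|x|\geq3$, the cutoff is positive near $I$. Thus $K_\eps$ vanishes on the arc $\Psi_w(I)$, and on the arcs $\Psi_{w_i}(I_i)$ for large $i$.

Choose a point of $I$ close to its center and off the two graphs, and let $p$ be its image under $\Psi_w$. The 2-jet of $K_\eps$ at $p$ is nonzero, and $K_\eps$ does not change sign near $p$. All zeros of $K_\eps$ near $p$ are therefore critical points, and the Hessian of $K_\eps$ at $p$ is nonzero. So these zeros lie on one smooth embedded curve $\Gamma$, namely the zero set of a suitable first derivative of $K_\eps$.

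The arc $\Psi_w(I)$ fills a neighborhood of $p$ in $\Gamma$, so $Y_w$ is tangent to $\Gamma$ there. For large $i$, a subarc of $\Psi_{w_i}(I_i)$ lies in this part of $\Gamma$, and $Y_{w_i}$ is tangent to it. Then $q_{w_i}=q_w$ on that subarc, a contradiction.
\end{proof}

\begin{lemma}\label{bend}
Let $r_1=r+2\nu+8$. There is $\delta_1\in(0,\delta_0)$ with the following property. If $\eps<\delta_1$ and $w$ is a solution with $|w|_{r_1}<\delta_1$, then there is $\dot w\in C^{\nu+7}(Q)$ such that
\[
\Phi'(w)\dot w=0\ \text{ on }Q,\qquad\frac{d}{dt}\Big|_{t=0}q_{w+t\dot w}\geq\frac12\ \text{ on }Q' .
\]
\end{lemma}

\begin{proof}
Let $m=2\nu+8$. Since $|k_w|_2\leq C\eps$ on $\cU$, condition \eqref{good} with $\eta=\eta_m$ is vacuous for small $\eps$. When $\eps=0$ and $w=0$ we have $L_w=\partial_y^2$, so in general $|L_w(xy)|_m\leq C\delta_1$.

Approximate $w$ in $C^{r_1}$ by smooth functions $w'$, and solve $L_{w'}u'=-L_{w'}(xy)$ by Lemma \ref{inverse} with $\theta=M=\tau=1$. Then $|u'|_{\nu+8}\leq C\delta_1$, so a subsequence converges in $C^{\nu+7}$ to some $u$. By \eqref{split}, $\dot w=xy+u$ satisfies $\Phi'(w)\dot w=0$. Its extension to $Q'$ is $xy+O(\delta_1)$ in $C^2$. The derivative of $q$ is therefore
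\[
(\nabla_{12}\dot w-q_w\nabla_{11}\dot w)/H_{11}=1+O(\delta_1).\qedhere
\]
\end{proof}

Let $l_0=\alpha_*+r_1+2\nu+10$. For $l\geq l_0$, let $\mathcal S_l$ be the set of solutions $w\in C^l(Q)\cap\cG_{\eta_{2l}}$ with $|w|_{r_1}<\delta_1$.

\begin{lemma}\label{upgrade}
If $\eps<\delta_1$, every $w\in\mathcal S_l$ is a limit in $C^{l-2\nu-10}(Q)$ of elements of $\mathcal S_{l+1}$.
\end{lemma}

\begin{proof}
We first bend $w$. For large $\theta$ put $t=\theta^{\nu+7-l}$ and $w_0=S_\theta(w+t\dot w)$. As $\theta\to\infty$ we have $w_0\to w$ in $C^{l-1}$, and
\[
|w_0|_{l+j}=O(\theta^j),\qquad|w_0-w-t\dot w|_2=O(\theta^{2-l}).
\]
Hence $|\Phi(w_0)|_0=O(t^2+\theta^{2-l})=O(\theta^{2-l})$. Apply Lemma \ref{NMlemma} with $\alpha=\beta=l-3$, and put $l'=l-\nu-5$. We obtain solutions $w^\theta$ which converge to $w$ in $C^{l'}$ and satisfy $|w^\theta-w_0|_2=O(t/\theta)$. Thus $w^\theta=w+t\dot w+o(t)$ in $C^2$, and so $q_{w^\theta}>q_w$ on $Q'$ for large $\theta$.

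Now let $\beta=l+\nu+3$. By Lemma \ref{generic}, $w'=w^\theta$ lies in $\cG_{\eta_{2\beta}}$ for all large $\theta$, and also $|w'|_{r_1}<\delta_1$. Fix such a $w'$. Apply Lemma \ref{NMlemma} to $S_\vartheta w'$, with $\alpha=l'-3$, this value of $\beta$, and parameter $\vartheta\to\infty$. The resulting solutions belong to $C^{l+1}$ and converge to $w'$ in $C^{l-2\nu-10}$. Since $\cG_{\eta_{2\beta}}$ is open and contained in $\cG_{\eta_{2l+2}}$, they eventually lie in $\mathcal S_{l+1}$.
\end{proof}

\subsection*{Conclusion}
We first fix $\eps$ so that $\mathcal S_{l_0}$ is nonempty. In Lemma \ref{NMlemma} take $w_0=0$, $\alpha=\beta=l_0+\nu+2$, and $\tau=M=1$. Fix $\theta\geq\theta_*$ with $C/\theta<\delta_1$ and $\theta^{-1/2}<\delta_0$. Then choose $\eps<\delta_1$ so small that $|\Phi(0)|_0\leq\theta^{-\alpha}$, and that $|k_w|_2<\frac12\eta_{2\beta}$ for all $w\in\cU$. The lemma gives an element $w^{l_0}$ of $\mathcal S_{l_0}$.

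With this $\eps$, Lemma \ref{upgrade} provides $w^l\in\mathcal S_l$ for all $l\geq l_0$, such that
\[
|w^{l+1}-w^l|_{l-2\nu-10}\leq2^{-l}.
\]
For each $j$, a tail of this sequence converges in $C^j(Q)$. The limit is therefore a $C^\infty$ solution. The corresponding $z$ has $|\nabla z|=O(\eps)$. In the case of \eqref{darboux}, $g-dz^2$ is then a smooth flat Riemannian metric. Near the origin it equals $dz_1^2+dz_2^2$ for smooth functions $z_1,z_2$, and $(z_1,z_2,z)$ is the required embedding. Theorem \ref{main} is proved.

\section{Proofs of Corollary \ref{cor} and Theorem \ref{jets}}\label{sec5}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (a), take $\gamma_\pm=\pm1$. Condition (O) is trivial.

In case (b), if $V(0)=0$ then the inequality cannot hold at a nearby point with $K<0$, and we are in case (a). Otherwise choose coordinates on a small square in which $V=\partial_y$. On $\{K<0\}$ we then have $K_y\neq0$ and $|K_x|\leq\frac12\Lambda|K_y|$ for some constant $\Lambda$. Let $U_\pm=\{K<0,\ \mp K_y>0\}$.

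Along a curve $x=\sigma(y)$ with $|\sigma'|\leq1/\Lambda$, the function $K$ decreases in $U_+$ and increases in $U_-$. So the curve meets $U_+$ in a final segment and $U_-$ in an initial segment. This proves (O), with two monotone pieces. It also shows that, within the square, $U_+=\{y>\gamma_+\}$ and $U_-=\{y<\gamma_-\}$, where
\[
\gamma_+(x)=\inf_{(x',y')\in U_+}(y'+\Lambda|x-x'|),\qquad\gamma_-(x)=\sup_{(x',y')\in U_-}(y'-\Lambda|x-x'|).
\]
If $U_\pm$ is empty we take $\gamma_\pm=\pm1$ instead. If we had $\gamma_-(x)>\gamma_+(x)$ for some $x$, a segment with $|\sigma'|\leq1/\Lambda$ would lead upward from $U_+$ to $U_-$, which is impossible. Thus (S) holds.

In case (c), let $K_n$ be the leading homogeneous term of $K$, of degree $n\geq1$. A small shear $x\mapsto x+\beta y$ preserves (S) and makes $K_n(0,1)\neq0$. For $\sigma$ as in (O) and $N\geq n$,
\[
\frac{d^n}{dt^n}\,\lambda^{-n}K(\lambda\sigma(t),\lambda t)=n!\,K_n(0,1)+O(\lambda+N^{-1}).
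\]
This does not vanish when $N$ is large and $\lambda$ is small, so (O) follows from Rolle's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jets}\,\textup{(i)}]
The case $K(0)\neq0$ is classical, so let $K(0)=0$. If $\nabla K(0)\neq0$, or if the origin is a nondegenerate critical point, then in suitable coordinates $K$ is one of $y$, $\pm(x^2+y^2)$, $x^2-y^2$. Corollary \ref{cor}(c) applies to each of these.

In the only remaining case, \eqref{general} holds in suitable coordinates with $K=-cy^2+O(|(x,y)|^3)$ and $c>0$. Repeat Section \ref{sec4} with $N=1$ and $\mu=c\eps^6$, but cut off $k$ differently: set $k_w=\mu(p-y^2)$, where
\[
p=\chi(x)\chi(y)\big(\mu^{-1}\rho\,K_\eps\circ\Psi+y^2\big).
\]
We have $\mu^{-1}K_\eps=-y^2+O(\eps^2)$ in every $C^j$, and $\Psi$ preserves $y$. Hence $p$ satisfies \eqref{tame}. The type II case of Theorem \ref{lin} then gives Lemma \ref{inverse} without condition \eqref{good}. The rest of the proof applies with every $\cG_\eta$ and $\cG_{\eta,\tau}$ replaced by $\cU$, and Lemma \ref{generic} is not needed.
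\end{proof}

\begin{proof}[Proof of Theorem \ref{jets}\,\textup{(ii)}]
We use the patch obstruction of \cite[Section 2]{OpenAI}, which may be stated as follows.

\textit{There is a smooth function $h_0$ on $\R$ with the following property. Let $g_0$ be a smooth metric near the square $[-3,3]^2$ of the $XY$-plane, whose curvature is a positive constant times $X^2-h_0(Y)$. Then $g_0$ has arbitrarily $C^\infty$-small perturbations, supported in $[-\frac1{10},\frac1{10}]^2$, for which no function $z$ smooth near $[-3,3]^2$ satisfies both \eqref{darboux} and}
\begin{equation}\label{height}
|\nabla z|<1,\qquad\nabla_{YY}z\neq0,\qquad|\nabla_{XY}z|\leq\tfrac1{100}|\nabla_{YY}z|
\end{equation}
\textit{throughout that square.}

The case $\ell=0$ is proved in \cite{OpenAI}, so we may take $\ell=x$. Put $y_n=2^{-n}$, $\beta_n=y_n/20$, and $\alpha_n=2^{-n^2}$. Let $h_1\in C_c^\infty(-5,5)$ equal $h_0$ on $[-4,4]$. Then
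\[
\varphi(y)=\sum_n\alpha_n^2\,h_1\big((y-y_n)/\beta_n\big)
\]
is smooth and flat at $0$, and its terms have disjoint supports. Near the origin let $g_0=dx^2+J^2dy^2$, where
\[
J_{xx}=-(x^2-\varphi(y))J,\qquad J(0,y)=J_x(0,y)=1 .
\]
In the coordinates $X=x/\alpha_n$, $Y=(y-y_n)/\beta_n$, its curvature near $[-3,3]^2$ is $\alpha_n^2(X^2-h_0(Y))$. For each large $n$, add a perturbation as above whose $C^n$ norm in the coordinates $x,y$ is at most $2^{-n}$. The resulting metric $g$ is smooth, and $g-g_0$ is flat at the origin. So its curvature agrees with $x^2$ to infinite order.

Suppose that $g$ has a smooth isometric immersion near the origin, with second fundamental form $b_{ij}$. We claim that $b_{22}(0,y)$ is not flat at $y=0$. As identities of Taylor series at the origin, the Gauss equation and one Codazzi equation read
\[
b_{11}b_{22}-b_{12}^2=x^2J^2,\qquad
\partial_xb_{22}-\partial_yb_{12}=JJ_xb_{11}-\frac{J_y}Jb_{12}+\frac{J_x}Jb_{22}.
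\]
Assume that the series of $b_{22}$ vanishes on $x=0$. The first equation gives $b_{12}=0$ there, and the second gives $\partial_xb_{22}=b_{11}$. Differentiating the first equation in $x$ now yields $b_{11}=\partial_xb_{22}=0$ on $x=0$. Its $x^2$ coefficient then reads $-(\partial_xb_{12})^2=1$, which is impossible. This proves the claim.

It follows that, for some $j$ and $c>0$, we have $|b_{22}|\geq c2^{-jn}$ on the $n$th square for all large $n$. Let $z$ be the component of the immersion along its unit normal at the origin. Near the origin, $z$ solves \eqref{darboux}, $|\nabla z|<1$, and $\nabla_{ij}z$ is a nonzero multiple of $b_{ij}$. On the $n$th square,
\[
\frac{|\nabla_{XY}z|}{|\nabla_{YY}z|}=\frac{\alpha_n|b_{12}|}{\beta_n|b_{22}|}\leq C2^{(j+1)n-n^2}.
\]
Thus \eqref{height} holds for large $n$, contrary to the choice of the perturbations.
\end{proof}

\section{Appendix}\label{sec6}

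\begin{proof}[Proof of Lemma \ref{osc}]
In $\overline{\cH_+}$ the function $G^2=\delta-k_0$ is positive, and its first and second derivatives are bounded by $\kappa$. Taylor's formula on horizontal and vertical segments gives
\begin{equation}\label{glaeser}
|\partial_xG^2|,\ |\partial_yG^2|\leq G^2/\ell+\kappa\ell\qquad(0<\ell\leq d).
\end{equation}
The same bound holds for $-\partial_yG^2$ with any $\ell>0$, so $G_y\geq-\sqrt\kappa$. If $G\leq d$, then $\ell=G$ gives $|G_x|\leq1$. If $G\geq d$, then $\ell=d$ gives $|\partial_xG^2|\leq\min\{1,2G^2/d\}\leq G\sqrt{2/d}$. This proves the first assertion.

Write $G(t)$ and $d(t)$ for the values at $(\sigma(t),t)$. Then $\frac12\leq d'\leq\frac32$. Let $t_0$ be the first time at which $G\leq\sqrt\kappa\,d$, or the final time if there is none. Before $t_0$, the negative part of $G_y/G$ is at most $\min\{1/d,\delta^{-1/2}\}$, and the integral of this is $O(\log(1/\delta))$. Moreover
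\[
\frac{d}{dt}\log G(t)=\frac{G_y}G+O(d^{-1/2}),\qquad\sqrt\delta\leq G\leq1 .
\]
So the positive part satisfies the same bound. It remains to treat $t\geq t_0$, where we may assume $G(t_0)\leq\sqrt\kappa\,d(t_0)$.

At $(\sigma(t_0),t_0)$ we have $|\nabla G^2|\leq C\kappa d(t_0)$ by \eqref{glaeser}. Taylor's formula about this point shows that $G\leq C\sqrt\kappa\,d$ at all $(x,t)$ with $t\geq t_0$ and $|x-\sigma(t)|\leq\frac12d(t)$. Taking $\ell=G/(C\sqrt\kappa)$ in \eqref{glaeser}, we get $|G_x|\leq C\sqrt\kappa$ at these points. The constants are absolute and $d(t)$ is increasing. For small $\kappa$ it follows that
\begin{equation}\label{lip}
(x,t)\in\cH_+\ \text{ and }\ |G_x(x,t)|\leq\tfrac1{100}\qquad\text{if }\ |x-\sigma(t)|\leq50\max_{t_0\leq t'\leq t}G(t').
\end{equation}

Fix $\ell>0$. We claim that fewer than $2^N$ components of $\{t\geq t_0:G(t)<4\ell\}$ meet $\{\ell\leq G\leq2\ell\}$. Otherwise there are $2^N-1$ consecutive intervals, which we call gaps, such that $G\leq2\ell$ at the ends of each gap and $G\geq4\ell$ somewhere inside it. Select the gap on which $G$ has the largest maximum. It divides the other gaps into two blocks. Keep the block with more gaps, and repeat. In this way we select $N$ distinct gaps from $N$ nested blocks. Let $x^*=\sigma(t^*)$, with $t^*$ in the last selected gap.

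Consider a selected gap, and let $M\geq4\ell$ be the maximum of $G$ on it. Then $G\leq M$ on the block from which it was selected, and that block contains $t^*$. So $|\sigma-x^*|\leq4M$ on the gap. The gap contains three successive times at which $G(t)$ equals $M/2$, $M$, $M/2$. By \eqref{lip}, $|G(x^*,t)-G(t)|\leq M/25$ at these times. Hence $G(x^*,\cdot)$ is monotone on none of the $N$ selected gaps. This is impossible for a function with at most $N$ monotone pieces, and the claim follows.

Now take one of these components. Let $J=[t_1,t_2]$ be the part of its closure starting at the first time at which $G\geq\ell$. On $J$ we have $|\sigma'|\leq8\ell$, so $\sigma(J)$ has length at most $16\ell$. By \eqref{lip}, $|G_x|\leq\frac1{100}$ and $G\leq5\ell$ on the rectangle $\sigma(J)\times J$. On this rectangle let
\[
\mathcal V(x,t)=\int_{t_1}^t|G_y(x,y)|\,dy=\max_{t_1\leq y_0\leq\dots\leq y_N\leq t}\ \sum_{j=1}^N|G(x,y_j)-G(x,y_{j-1})| .
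\]
The second expression shows that $\mathcal V\leq5N\ell$ and that $\mathcal V$ is $N$-Lipschitz in $x$. Therefore $\frac d{dt}\mathcal V(\sigma(t),t)\geq|G_y|-8N\ell$ almost everywhere, and $\int_J|G_y|\,dt\leq21N\ell$ along the arc.

Consequently the integral of $|G_y|/G$ over $\{t\geq t_0:\ell\leq G\leq2\ell\}$ is at most $21N2^N$. Summing over the $O(\log(1/\delta))$ relevant dyadic values of $\ell$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{exp}]
By scaling we may take $h=1$. Let $I=(\alpha,\beta)$. Then
\[
\varphi=p_1(x-\alpha)e^{\alpha-x}+p_2(\beta-x)e^{x-\beta},
\]
where $p_1,p_2$ are polynomials of degree less than $s$, and a term is absent if the corresponding endpoint is infinite. The norm $\|\varrho\varphi'\|_{L^2(I)}$ is bounded by a constant times the largest coefficient of $p_1,p_2$. If $|I|\geq B$ with $B=B(s)$ large, each term is exponentially small near the opposite endpoint. The coefficients are then bounded by $C\|\varphi\|_{L^2(I\cap\{\varrho\leq1\})}$, as required.

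If $|I|\leq B$, rescale $I$ to $(0,1)$. The equation becomes $(\lambda^2-\partial_x^2)^s\varphi=0$ with $\lambda=|I|\in[0,B]$, and it suffices to show that
\[
\|\varphi'\|_{L^2(0,1)}\leq C\|\varphi\|_{L^2(0,1/B)} .
\]
Both sides depend continuously on $\lambda$ and on the Cauchy data of $\varphi$ at $0$, and the right side is positive for nonzero data. The inequality follows by compactness.
\end{proof}

\end{document}
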